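\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem{theorem}{Theorem}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\DEF}{\mathsf{DEF}}
\newcommand{\lev}{\mathrm{level}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\To}{\Rightarrow}

\title{Interval Completion:\\ $O(\sqrt{\log n})$-Approximation for the Number of Added Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Interval completion asks for the fewest edges whose addition turns a graph into an interval graph, and is a classical problem in graph modification and sparse matrix computation. Polylogarithmic approximations have been known since 1991 when the edges of the input graph are counted in the cost. For the number of added edges itself, the best ratio we are aware of is linear in the number $n$ of vertices. We present two algorithms for this objective. Both solve one cut problem on pairs of vertices, and then arrange the endpoints of the intervals in a hierarchy without computing any further cut. The first one builds the hierarchy from a degree sequence and a pruning rule, borrowing the use of degrees from the approach of Manghiuc and Sun~\cite{MS21} to hierarchical clustering, and has ratio $O(\log^{3/2}n)$. The second one, our main result, loses only a constant factor over the cut problem, and has ratio $O(\sqrt{\log n})$ on every graph. We deduce the same ratio for consecutive-ones augmentation and for minimum fill-in of AT-free graphs, and a constant ratio for chain completion.
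\end{abstract}

\tableofcontents

\section{Introduction}

An interval graph is the intersection graph of a family of intervals on the line. In the \emph{interval completion} problem we are given a graph $G$ with $n$ vertices and $m$ edges, and look for the least number $\OPT_G$ of edges whose addition makes $G$ an interval graph. The problem is \textsf{NP}-hard, and appears in the book of Garey and Johnson~\cite[Problem GT35]{GJ79}. For a sparse symmetric matrix, $\OPT_G$ is the least number of zeros inside the envelope over all symmetric reorderings. For overlap data, it is the least number of missed overlaps that explains the observations.

The approximation algorithms for this problem, starting with~\cite{RAK91}, approximate the total size $m+\OPT_G$ of the supergraph. Such a guarantee says little when $G$ is close to an interval graph, since it allows an algorithm to add $\Omega(m)$ edges where a few would do. Whether $\OPT_G$ itself can be approximated within a polylogarithmic factor has, to the best of our knowledge, remained open.

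\subsection{Our contribution}

We answer this question in the affirmative. Our first algorithm resembles the work of Manghiuc and Sun~\cite{MS21} on Dasgupta's cost function. They replace recursive cut computations by one partitioning phase. After it, they build their hierarchy from the degree sequence at dyadic scales, and prune the parts whose crossing edges are too expensive. We borrow their use of degrees at dyadic scales, although none of their lemmas is needed.

Our partitioning phase acts on \emph{pairs} of vertices. It discards a small set of non-edges, called \emph{defects}, and decides for every other non-edge which of its vertices lies to the left. These decisions are only locally consistent, and may contain many cycles. We turn them into intervals by splitting the $2n$ endpoints recursively. Each split is led by a vertex from the lowest dyadic class of degrees in the graph of defects, and its neighbours in that graph are pruned. As a result, every vertex pays in proportion to its own degree.

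\begin{theorem}[informal statement of Theorem~\ref{thm:degree}]
A locally consistent orientation with $D$ defects can be turned, in deterministic polynomial time, into an interval completion with $O(D\log n)$ added edges. This gives an $O(\log^{3/2}n)$-approximation of $\OPT_G$.
\end{theorem}

The proof identifies the only two ways in which a split can create an edge. For our second and main result we show that, if the vertices of positive degree are treated in random order, then each defect causes only a constant number of these events in expectation.

\begin{theorem}[informal statement of Theorem~\ref{thm:main}]
There is a randomised polynomial-time algorithm that turns any $n$-vertex graph $G$ into an interval graph by adding, with high probability, $O(\sqrt{\log n})\cdot\OPT_G$ edges.
\end{theorem}

The factor $O(\sqrt{\log n})$ comes entirely from one call to an algorithm for Min 2CNF Deletion~\cite{ACMM05}; everything else loses a factor of $25$ in expectation. Some super-constant loss is to be expected. Indeed, a ratio for $\OPT_G$ is also a ratio for $m+\OPT_G$, and the latter has no constant-factor approximation under the Small Set Expansion Hypothesis~\cite{WAPL14}; see also the recent hardness results of Bonnet~\cite{Bon26}.

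\subsection{Related work}

For the total size $m+\OPT_G$, Ravi, Agrawal and Klein~\cite{RAK91} gave an $O(\log^2n)$-approximation. Spreading metrics improved this to $O(\log n\log\log n)$~\cite{ENRS00}, to $O(\log n)$~\cite{RR04}, and to $O(\sqrt{\log n}\log\log n)$~\cite{CHKR10}; see also~\cite{FL07}. The number of added edges has mainly been studied as a parameter for exact algorithms~\cite{VHPT09,Cao16,BFPP18}. An $O(n)$-approximation of it follows from Cao's constant-factor approximation for interval vertex deletion~\cite{Cao16}, by joining the deleted vertices to all the others. We know of no better ratio in the literature.

The same two objectives are distinguished for chordal supergraphs, as discussed by Cao and Sandeep~\cite{CS16}. For minimum fill-in and for chain completion, Natanzon, Shamir and Sharan~\cite{NSS00} find a solution with $O(k^2)$ added edges when $k$ suffice. Feder, Mannila and Terzi~\cite{FMT09} give a constant ratio for chain completion when all edges are counted.

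Two of our tools have well-known origins. Without defects, our consistency condition is a form of the forcing relation used to characterise comparability graphs and interval graphs~\cite{Gho62,GH64,FHHR12}. Sorting a tournament by random pivots, and the symmetry argument on directed triangles in Lemma~\ref{lem:symmetry}, are due to Ailon, Charikar and Newman~\cite{ACN08}. Van Zuylen and Williamson~\cite{vZW09} showed how to make pivoting respect hard constraints by keeping them out of directed triangles. Closest in spirit is the work of Veldt~\cite{Vel22}, who approximates cluster deletion by first covering local conflicts and then pivoting. The additional difficulty here is that our tournament can have many directed triangles that contain no defect, and these cannot be charged directly. Lemma~\ref{lem:witness} shows that such a triangle creates an edge only after an earlier triangle with a defect has been split.

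\subsection{Organisation}

Section~\ref{sec:pre} fixes the notation. Section~\ref{sec:degree} introduces local orientations and pivot trees, and analyses the algorithm based on degrees. Section~\ref{sec:main} proves the main result, and Section~\ref{sec:app} derives its applications. Section~\ref{sec:con} lists the questions that we leave open.

\section{Preliminaries}\label{sec:pre}

Let $G=(V,E)$ be a simple undirected graph with $n\geq2$ vertices. We write $u\sim v$ if $u=v$ or $uv\in E$. A \emph{non-edge} is an unordered pair $uv$ with $u\not\sim v$. A \emph{tournament} has exactly one arc between any two distinct elements, and a \emph{directed triangle} is a set of three elements whose arcs form a directed cycle.

\subsection{Interval completion}

Every vertex $v$ has a \emph{left endpoint} $l_v$ and a \emph{right endpoint} $r_v$. These are formal symbols, and $U$ is the set of all $2n$ of them. For $e\in U$, we write $\bar e$ for the other endpoint of the same vertex.

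\begin{definition}[Layout]
A \emph{layout} of $G$ is a linear order $<$ on $U$ such that $l_u<r_v$ whenever $u\sim v$. A non-edge $uv$ is \emph{filled} if $l_u<r_v$ and $l_v<r_u$. The \emph{cost} of the layout is the number of filled non-edges.
\end{definition}

The intervals $[l_v,r_v]$ of a layout represent the graph obtained from $G$ by adding the filled non-edges. Conversely, every interval supergraph of $G$ has a representation with distinct endpoints, and their order is a layout. Hence $\OPT_G$ is the minimum cost of a layout.

\subsection{Clause deletion}

The following result is the only external ingredient of our two theorems.

\begin{lemma}[Min 2CNF Deletion, \cite{ACMM05}]\label{lem:acmm}
There is a randomised polynomial-time algorithm that, given a 2CNF formula on $N$ variables, finds with high probability an assignment whose number of unsatisfied clauses is $O(\sqrt{\log N})$ times the minimum.
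\end{lemma}

\section{Interval completion from a degree sequence}\label{sec:degree}

In this section we obtain a polylogarithmic approximation. Section~\ref{sec:local} gives the lower bound on $\OPT_G$ against which all costs are measured. Section~\ref{sec:trees} develops the hierarchies shared by both algorithms. The first algorithm is stated in Section~\ref{sec:alg1} and analysed in Section~\ref{sec:an1}.

\subsection{Lower bounding \texorpdfstring{$\OPT_G$}{OPT} with local orientations}\label{sec:local}

\begin{definition}[Local orientation]
Two ordered pairs $(a,b)$ and $(c,d)$ with $a\not\sim b$ and $c\not\sim d$ \emph{conflict} if $a\sim d$ and $c\sim b$. A \emph{local orientation} of $G$ is a set of ordered pairs $(u,v)$ with $u\not\sim v$, no two of which conflict. We write $u\to v$ for its members. A non-edge $uv$ is a \emph{defect} if neither $u\to v$ nor $v\to u$. We denote by $\DEF_G$ the minimum number of defects of a local orientation.
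\end{definition}

We read $u\to v$ as ``$u$ should lie to the left of $v$''. Since $\sim$ is reflexive, every local orientation satisfies
\begin{equation}\label{eq:two}
u\to v\to w\quad\text{implies}\quad u\not\sim w .
\end{equation}
In particular, $u\to v$ and $v\to u$ never hold together. Thus, for any $u,v\in V$, exactly one of the following holds: $u\sim v$, $u\to v$, $v\to u$, or $uv$ is a defect.

\begin{lemma}\label{lem:relax}
It holds that $\DEF_G\leq\OPT_G$. Moreover, a local orientation with $O(\sqrt{\log n})\cdot\DEF_G$ defects can be found with high probability in polynomial time.
\end{lemma}

\begin{proof}
Take an optimal layout, and set $u\to v$ whenever $r_u<l_v$. A conflict between $a\to b$ and $c\to d$ would give $r_a<l_b<r_c<l_d<r_a$. So this is a local orientation, and its defects are the filled non-edges.

For the second statement, take a Boolean variable $z_{uv}$ for every ordered pair with $u\not\sim v$, and a clause $z_{uv}\vee z_{vu}$ for every non-edge. For every two conflicting pairs $(a,b)$ and $(c,d)$, take $n^2$ new variables $s$, each with the two clauses $\neg z_{ab}\vee s$ and $\neg s\vee\neg z_{cd}$. If $z_{ab}$ and $z_{cd}$ are both true, then at least $n^2$ of these clauses are unsatisfied; otherwise, all of them can be satisfied. Hence some assignment leaves only $\DEF_G$ clauses unsatisfied. The formula has $O(n^6)$ variables, so Lemma~\ref{lem:acmm} finds an assignment with $c=O(\sqrt{\log n})\cdot\DEF_G$ unsatisfied clauses. If $c<n^2$, the true variables $z_{uv}$ form a local orientation with at most $c$ defects. If $c\geq n^2$, the empty orientation has at most $c$ defects.
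\end{proof}

A local orientation is much weaker than a layout. Three isolated vertices can be oriented cyclically without any defect. Nor do the defects form a completion: on the path $abcd$, the orientation $a\to c$, $b\to d$ has the single defect $ad$, and adding it creates an induced $4$-cycle.

From now on we fix a local orientation, and let $Y$ be its set of defects. The \emph{degree} $d_v$ of a vertex $v$ is the number of defects containing $v$. The degree of an endpoint is that of its vertex.

\subsection{Pivot trees and their properties}\label{sec:trees}

We first extend the local orientation to a tournament $\To$ on $U$, by the following rules:
\begin{enumerate}[label=$(T\arabic*)$]
\item $r_u\To l_v$ if $u\to v$, and $l_v\To r_u$ otherwise;
\item $r_u\To r_v$ if $u\to w\sim v$ for some vertex $w$;
\item $l_u\To l_v$ if $u\sim w\to v$ for some vertex $w$.
\end{enumerate}
The pairs not covered by these rules are oriented arbitrarily. The rules never prescribe a loop or two opposite arcs. For $(T2)$, the relations $u\to w\sim v$ and $v\to w'\sim u$ would make $(u,w)$ and $(v,w')$ conflict. For $(T3)$, the relations $u\sim w\to v$ and $v\sim w'\to u$ would make $(w,v)$ and $(w',u)$ conflict.

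We call an arc \emph{defective} if the vertices of its two ends form a defect. There are exactly $4|Y|$ defective arcs.

\begin{lemma}\label{lem:tour}
The tournament has the following properties:
\begin{enumerate}[label=(\roman*)]
\item If $u\to v$, then $e\To f$ for every endpoint $e$ of $u$ and every endpoint $f$ of $v$.
\item If $u\sim v$, then $l_u\To r_v$, and no $p\in U$ satisfies $r_v\To p\To l_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), rule $(T1)$ gives $r_u\To l_v$ and $l_u\To r_v$. Rule $(T2)$ with $w=v$ gives $r_u\To r_v$, and rule $(T3)$ with $w=u$ gives $l_u\To l_v$.

For (ii), rule $(T1)$ gives $l_u\To r_v$. Suppose that $r_v\To p\To l_u$. If $p=r_w$, then $w\to u\sim v$, so $p\To r_v$ by $(T2)$. If $p=l_w$, then $u\sim v\to w$, so $l_u\To p$ by $(T3)$. Both cases are contradictory.
\end{proof}

\begin{definition}[Pivot tree]
A \emph{pivot tree} is a rooted tree whose nodes are nonempty subsets of $U$, and whose root is $U$. Every node $S$ has a \emph{pivot} $p\in S$ and a \emph{pruned set} $P\subseteq S\setminus\{p\}$. For each vertex, $P$ contains either all or none of its endpoints in $S$. The children of $S$ are the nonempty sets among
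\[
S^-\triangleq\{e\in S\setminus P: e\To p\},\qquad S^+\triangleq\{e\in S\setminus P: p\To e\}.
\]
The \emph{order of $S$} lists, in turn, the left endpoints in $P$, the order of $S^-$, the pivot $p$, the order of $S^+$, and the right endpoints in $P$. The first and last groups are ordered arbitrarily. The order $<$ of the tree is that of its root.
\end{definition}

The nodes containing a given nonempty set of endpoints form a path from the root, so there is a lowest such node. Notice also that all our definitions have a \emph{mirror symmetry}: they are preserved if we reverse $\to$, $\To$ and $<$, and exchange $l_v$ with $r_v$ for every $v$.

\begin{lemma}\label{lem:layout}
The order of any pivot tree is a layout of $G$.
\end{lemma}

\begin{proof}
Let $u\sim v$, and let $S$ be the lowest node containing $l_u$ and $r_v$. If $l_u$ is pruned at $S$, it precedes all right endpoints in $S$. If $r_v$ is pruned at $S$, it follows all left endpoints in $S$. Otherwise, one of the two is the pivot, or they lie in different children. In both cases Lemma~\ref{lem:tour}(ii) gives $l_u<r_v$.
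\end{proof}

Our next goal is to understand how a pair $x\to y$ can be filled. The first claim shows that a pivot which reverses $r_x$ and $l_y$ without the help of a defect sees the whole of $y$ on its left and the whole of $x$ on its right.

\begin{claim}\label{cl:first}
Let $x\to y$, and let $p$ be an endpoint of a vertex $q$ with $l_y\To p\To r_x$. If neither $qx$ nor $qy$ is a defect, then $y\to q\to x$.
\end{claim}

\begin{proof}
Lemma~\ref{lem:tour}(i) excludes $x\to q$ and $q\to y$. By mirror symmetry, which exchanges the roles of $x$ and $y$, we may assume that $p=r_q$. If $q\sim y$, then $x\to y\sim q$ and $(T2)$ give $r_x\To p$, a contradiction. The only possibility left for the pair $qy$ is $y\to q$. Now $x\to y\to q$ and \eqref{eq:two} give $x\not\sim q$, and the only possibility left for the pair $qx$ is $q\to x$.
\end{proof}

Such a pivot merely exchanges $x$ and $y$, unless an earlier pivot has already separated the two endpoints of one of them. The second claim finds a defect at that earlier pivot.

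\begin{claim}\label{cl:second}
Let $q\to x$, let $p$ be an endpoint of $q$, and let $p'$ be an endpoint of a vertex $q'$. If $l_x\To p'\To r_x$ and $p'\To p$, then $q'x$ or $q'q$ is a defect.
\end{claim}

\begin{proof}
Suppose that neither is a defect. Lemma~\ref{lem:tour}(i) excludes $q'\to x$ and $x\to q'$, so $q'\sim x$. It also excludes $q\to q'$. Moreover, $q'\to q$ is impossible, since $q'\to q\to x$ would contradict \eqref{eq:two}. Hence $q'\sim q$.

From $q'\sim q\to x$ and $(T3)$ we obtain $l_{q'}\To l_x$. As $l_x\To p'$, this forces $p'=r_{q'}$. However, $l_q\To r_{q'}$ holds by Lemma~\ref{lem:tour}(ii), and $r_q\To r_{q'}$ holds by $q\to x\sim q'$ and $(T2)$. So $p\To p'$ for both choices of $p$, a contradiction.
\end{proof}

The two claims combine into the lemma on which both of our analyses rest.

\begin{lemma}[Witness Lemma]\label{lem:witness}
Consider any pivot tree, and a pair $x\to y$ that is filled in its order. Let $S$ be the lowest node containing $r_x$ and $l_y$, and let $p$ be its pivot. Suppose that neither $r_x$ nor $l_y$ is pruned at $S$. Then $\{p,r_x,l_y\}$ is a directed triangle, and one of the following holds:
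\begin{enumerate}[label=$(W\arabic*)$]
\item A defective arc joins $p$ with $r_x$ or with $l_y$.
\item There are a proper ancestor $S'$ of $S$ with pivot $p'$, and an endpoint $e\in\{l_x,r_y\}$ that lies in $S'$ and is not pruned at $S'$, such that $\{p',p,e\}$ is a directed triangle and a defective arc joins $p'$ with $p$ or with $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $xy$ is filled, we have $l_y<r_x$, whereas $r_x\To l_y$. So neither of these endpoints is the pivot of $S$, and $l_y\in S^-$ and $r_x\in S^+$. This gives the directed triangle $r_x\To l_y\To p\To r_x$.

Assume that $(W1)$ fails, and let $q$ be the vertex of $p$. By Claim~\ref{cl:first} we have $y\to q\to x$, and hence
\begin{equation}\label{eq:swap}
r_y\To p\To l_x
\end{equation}
by Lemma~\ref{lem:tour}(i). Suppose that both $l_x$ and $r_y$ lie in $S$. They are not pruned at $S$, because $r_x$ and $l_y$ are not. Then \eqref{eq:swap} gives $r_y<l_x$, contradicting that $xy$ is filled. So one of them lies outside $S$, and by mirror symmetry we may assume that $l_x\notin S$.

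Let $S'$ be the lowest ancestor of $S$ containing $l_x$, and let $p'$ be its pivot. The set $S$ is contained in a child of $S'$, and $l_x$ is not in that child. In particular, $r_x$ is not pruned at $S'$, and so neither is $l_x$. If that child were $(S')^-$, we would have $r_x<l_x$, contrary to Lemma~\ref{lem:layout}. Hence $S\subseteq(S')^+$, which gives $p'\To p$ and $p'\To r_x$. Since $p\To l_x$, we have $p'\neq l_x$, and therefore $l_x\in(S')^-$. Thus $l_x\To p'\To p\To l_x$ is a directed triangle, and Claim~\ref{cl:second} yields $(W2)$ with $e=l_x$.
\end{proof}

\subsection{The algorithm based on degrees}\label{sec:alg1}

It remains to choose the pivots and the pruned sets. The following example shows that a careless choice can turn one defect into many edges.

\begin{example}
Let $G$ have the vertices $q,x_1,\dots,x_k,y$ and no edges. Orient every pair according to this list, except for the single defect $qy$, and let $r_q\To r_y$. Suppose that nothing is pruned and that the first pivot is $r_q$. Then $l_y$ goes to the left. The right child consists of $r_y$ and the endpoints of the $x_i$, and the tournament on it is transitive with $r_y$ last. So all $k$ pairs $x_iy$ are filled. On the other hand, a first pivot of degree zero separates $q$ from $y$ at once, and nothing is filled.
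\end{example}

This suggests that pivots of low degree should come first. We define $\lev(v)\triangleq0$ if $d_v=0$, and $\lev(v)\triangleq1+\lfloor\log_2d_v\rfloor$ otherwise. An endpoint has the level of its vertex. Algorithm~\ref{alg:degree}, started on $U$, takes a balanced pivot from the lowest level present and prunes the other ends of its defective arcs.

\begin{algorithm}[H]
\DontPrintSemicolon
\lIf{$S=\emptyset$}{\Return the empty tree}
Let $B$ be the set of endpoints of minimum level in $S$\;
Choose $p\in B$ minimising $\max\big\{|\{e\in B:e\To p\}|,\ |\{e\in B:p\To e\}|\big\}$\;
Let $P$ be the set of endpoints in $S$ joined with $p$ by a defective arc\;
\Return the node $S$ with pivot $p$, pruned set $P$, and subtrees \texttt{DegreePrune}$(S^-)$ and \texttt{DegreePrune}$(S^+)$\;
\caption{\texttt{DegreePrune}$(S)$}\label{alg:degree}
\end{algorithm}

\begin{theorem}\label{thm:degree}
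Let $h\triangleq1+\log_{4/3}(2n)$. Given a local orientation with defect set $Y$, Algorithm~\ref{alg:degree} computes a layout in deterministic polynomial time. Every filled non-edge outside $Y$ can be charged to one of its two vertices so that each vertex $v$ is charged at most $8h\,d_v$ times. In particular, the cost is at most $(1+16h)|Y|$, which is $O(\log^{3/2}n)\cdot\OPT_G$ for the orientation of Lemma~\ref{lem:relax}.
\end{theorem}

\subsection{Analysis of the algorithm}\label{sec:an1}

We first bound the number of pivots of each level that an endpoint can meet.

\begin{lemma}\label{lem:depth}
For every $i$, a path from the root of the tree contains at most $h$ nodes whose pivot has level $i$.
\end{lemma}

\begin{proof}
Consider a node with $|B|=b$, and the tournament restricted to $B$. Any $s$ elements span $s(s-1)/2$ arcs. So for every integer $j\geq0$, at most $2j+1$ elements have in-degree at most $j$, and the same holds for out-degrees. Let $j\geq-1$ be the largest integer with $4j+2<b$. Then some element has both in-degree and out-degree at least $j+1\geq(b-2)/4$, and hence both at most $b-1-(b-2)/4<3b/4$. Therefore each child contains fewer than $3b/4$ elements of $B$.

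Along the path, the number of endpoints of level $i$ starts at $2n$ or less and never grows. It is positive at each node with a pivot of level $i$, and shrinks by a factor of $3/4$ after each such node. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The algorithm builds a pivot tree, whose order is a layout by Lemma~\ref{lem:layout}. Distinct nodes have distinct pivots, so there are at most $2n$ nodes and the running time is polynomial.

At any node, no defective arc joins the pivot with an unpruned endpoint. This rules out $(W1)$. It also rules out $(W2)$, where $p$ is unpruned at $S'$ because it lies in a descendant of $S'$. By Lemma~\ref{lem:witness}, every filled non-edge outside $Y$ therefore has a node that contains an endpoint of each of its two vertices, and at which one of these vertices is pruned. We charge the non-edge to the other vertex.

Fix a vertex $v$. At a node whose pivot belongs to $q$, at most $d_q$ vertices are pruned, so $v$ is charged at most $d_q$ times there. If the node contains an endpoint of $v$, then $\lev(q)\leq\lev(v)$. Hence $v$ is never charged when $d_v=0$. Otherwise, notice that the nodes containing an endpoint of $v$ lie on two paths from the root, and that a pivot of level $i$ has degree less than $2^i$. By Lemma~\ref{lem:depth}, the charge of $v$ is at most
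\[
2h\sum_{i=1}^{\lev(v)}2^i\leq4h\cdot2^{\lev(v)}\leq8h\,d_v .
\]
Since $\sum_vd_v=2|Y|$, the cost is at most $|Y|+16h|Y|$.
\end{proof}

\section{Interval completion with a constant loss}\label{sec:main}

Algorithm~\ref{alg:degree} stretches a pruned vertex to the ends of its node, and the other vertices may pay for this at logarithmically many nodes. In this section we remove that factor. We prune nothing, and show that the events $(W1)$ and $(W2)$ are rare when the pivots are random.

\subsection{The algorithm with random pivots}

We keep only two degree classes. Endpoints of degree zero still come first, and all the others are equally likely to be chosen.

\begin{algorithm}[H]
\DontPrintSemicolon
\lIf{$S=\emptyset$}{\Return the empty tree}
\eIf{$S$ contains an endpoint of degree zero}{Let $p$ be any such endpoint\;}{Choose $p\in S$ uniformly at random\;}
\Return the node $S$ with pivot $p$, pruned set $\emptyset$, and subtrees \texttt{RandomPivot}$(S^-)$ and \texttt{RandomPivot}$(S^+)$\;
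\caption{\texttt{RandomPivot}$(S)$}\label{alg:random}
\end{algorithm}

\begin{theorem}\label{thm:main}
Given a local orientation with defect set $Y$, Algorithm~\ref{alg:random} started on $U$ computes in polynomial time a layout of expected cost at most $25|Y|$, in which no filled non-edge contains a vertex of degree zero. Consequently, every graph $G$ satisfies
\[
\DEF_G\leq\OPT_G\leq25\cdot\DEF_G,
\]
and a layout of cost $O(\sqrt{\log n})\cdot\OPT_G$ can be found with high probability in polynomial time.
\end{theorem}

\subsection{Analysis of the algorithm}

We call a set of endpoints \emph{uniform} if it contains no endpoint of degree zero. An ordered triple $(a,b,c)$ of endpoints is \emph{split} if $\{a,b,c\}$ is a directed triangle contained in a node whose pivot is $a$. A split triple $(a,b,c)$ is \emph{critical} if the arc between $a$ and $b$ is defective.

The first lemma is the symmetry argument of~\cite{ACN08}. We state it for an arbitrary initial set, since we will also apply it to subtrees.

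\begin{lemma}\label{lem:symmetry}
Run Algorithm~\ref{alg:random} on a set $S_0\subseteq U$. Let $a,b\in S_0$ be distinct, and let $a$ have positive degree. Then the expected number of endpoints $c$ for which $(a,b,c)$ is split is at most $1$.
\end{lemma}

\begin{proof}
For each $c\in S_0$ that forms a directed triangle with $a$ and $b$, let
\[
\pi_c\triangleq\sum_{\substack{S\text{ uniform}\\ \{a,b,c\}\subseteq S}}\frac{\Pr[S\text{ is a node}]}{|S|}.
\]
Each endpoint is the pivot of at most one node, and $a$ can be the pivot only of a uniform node. Hence
\[
\Pr[(a,b,c)\text{ is split}]=\pi_c\leq\Pr[(c,a,b)\text{ is split}].
\]
If $(c,a,b)$ is split at a node, then $a$ and $b$ go to different children of it. So $c$ is the pivot of the lowest node containing $a$ and $b$, and this happens for at most one $c$. Therefore $\sum_c\pi_c\leq1$.
\end{proof}

Let $C$ be the number of critical triples. Let $F_1$ and $F_2$ be the numbers of filled pairs $x\to y$ that satisfy $(W1)$ and $(W2)$, respectively. Since nothing is pruned, Lemma~\ref{lem:witness} shows that the cost of the layout is at most
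\begin{equation}\label{eq:cost}
|Y|+F_1+F_2 .
\end{equation}
We bound the last two terms separately.

\begin{lemma}\label{lem:F1}
It holds that $\Ex[F_1]\leq\Ex[C]\leq8|Y|$.
\end{lemma}

\begin{proof}
If $x\to y$ satisfies $(W1)$, then $(p,r_x,l_y)$ or $(p,l_y,r_x)$ is critical. The last two entries of the triple determine $x$ and $y$, so $F_1\leq C$. There are $8|Y|$ ordered pairs $(a,b)$ joined by a defective arc, and in each of them $a$ has positive degree. Summing Lemma~\ref{lem:symmetry} over these pairs gives $\Ex[C]\leq8|Y|$.
\end{proof}

\begin{lemma}\label{lem:F2}
It holds that $\Ex[F_2]\leq2\cdot\Ex[C]$.
\end{lemma}

\begin{proof}
For every ordered triple $\tau=(a,b,c)$ and each of the two choices $(p,e)\in\{(b,c),(c,b)\}$, we define a random variable $X_{\tau,p,e}$. Suppose that $\tau$ is critical, and that $p$ and $\bar e$ are distinct elements of the same child $S_0$ of the node with pivot $a$. Then $X_{\tau,p,e}$ is the number of endpoints $z$ for which $(p,\bar e,z)$ is split in the subtree of $S_0$. In all other cases, $X_{\tau,p,e}=0$.

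We first show that these variables count all the pairs in question. Let $x\to y$ satisfy $(W2)$, with $S,p,S',p'$ and $e$ as in Lemma~\ref{lem:witness}. One of $(p',p,e)$ and $(p',e,p)$ is a critical triple $\tau$. The endpoint $\bar e$ is one of $r_x$ and $l_y$; let $z$ be the other one. The triple $(p,\bar e,z)$ is split at $S$, and $S$ lies in the subtree of a child of $S'$. So $z$ is counted by $X_{\tau,p,e}$. Since $e$ and $z$ determine $x$ and $y$, we obtain
\begin{equation}\label{eq:F2}
F_2\leq\sum_{\tau}\sum_{(p,e)}X_{\tau,p,e}.
\end{equation}

Now fix $\tau=(a,b,c)$ and $(p,e)$, and condition on the pivots of all nodes containing $a$. They determine whether $\tau$ is critical, and whether the child $S_0$ exists. Suppose that both hold. The node with pivot $a$ is uniform, since $a$ has positive degree, and so $p$ has positive degree too. The subtree of $S_0$ is a fresh run of the algorithm on $S_0$. By Lemma~\ref{lem:symmetry}, the conditional expectation of $X_{\tau,p,e}$ is at most $1$. Hence
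\[
\Ex[X_{\tau,p,e}]\leq\Pr[\tau\text{ is critical}],
\]
and the lemma follows from \eqref{eq:F2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm builds a pivot tree with at most $2n$ nodes, whose order is a layout by Lemma~\ref{lem:layout}. By \eqref{eq:cost} and Lemmas~\ref{lem:F1} and~\ref{lem:F2}, its expected cost is at most
\[
|Y|+8|Y|+16|Y|=25|Y| .
\]
Both vertices of a defect have positive degree. For any other filled pair $x\to y$, Lemma~\ref{lem:witness} gives a node, $S$ or $S'$, that contains $r_x$ and $l_y$ and has a pivot of positive degree. This node is uniform, so $x$ and $y$ have positive degree as well.

Applying the bound to an optimal local orientation gives $\OPT_G\leq25\cdot\DEF_G$, and $\DEF_G\leq\OPT_G$ is part of Lemma~\ref{lem:relax}. Finally, take the orientation found by that lemma. By Markov's inequality, one run has cost at most $50|Y|=O(\sqrt{\log n})\cdot\OPT_G$ with probability at least $1/2$. The best of $n$ independent runs meets this bound with high probability.
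\end{proof}

\section{Applications}\label{sec:app}

We apply Theorem~\ref{thm:main} to three related problems. In each of them only the changes to the input are counted, and the algorithms are randomised and run in polynomial time.

\subsection{Consecutive-ones augmentation}

Given a $0/1$ matrix, this problem asks to change the fewest zeros into ones so that, for some order of the columns, the ones in every row are consecutive~\cite{GJ79}.

\begin{corollary}
Consecutive-ones augmentation of an $a\times b$ matrix has an $O(\sqrt{\log(a+b)})$-approximation.
\end{corollary}

\begin{proof}
Let $\kappa$ be the optimum. One can test in polynomial time whether $\kappa=0$~\cite{BL76}, so assume that $\kappa\geq1$. Set $M\triangleq ab+a^2$. The graph $G$ has one vertex for each row, and a clique $K_j$ of $M$ vertices for each column $j$. Row $i$ is joined to all of $K_j$ if the entry $(i,j)$ is one, and there are no other edges.

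Place the cliques at distinct points in an optimal column order, and let each row span its ones. This adds at most $M\kappa$ edges between rows and cliques, and at most $a^2$ edges between rows. Hence $\OPT_G\leq2M\kappa$.

It now suffices to turn a layout of cost $c$ into a solution with at most $c/M$ changes. If $c\geq M^2$, we change every zero, which takes at most $ab\leq c/M$ changes. Otherwise, let $Z_j$ be the intersection of the intervals of $K_j$. It is nonempty, since pairwise intersecting intervals have a common point. The intervals $Z_j$ are disjoint, as two intersecting ones would account for $M^2$ filled non-edges. Order the columns as the $Z_j$, and set the entry $(i,j)$ to one exactly when the interval of row $i$ meets $Z_j$. The ones of every row are then consecutive. An original one at $(i,j)$ is kept, because $K_j\cup\{i\}$ is a clique. Each new one accounts for $M$ filled non-edges of its own.
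\end{proof}

\subsection{Minimum fill-in and chain completion}

Minimum fill-in asks for the fewest edges whose addition makes a graph chordal. A graph is \emph{AT-free} if it has no three pairwise non-adjacent vertices such that any two of them are joined by a path avoiding the neighbours of the third.

\begin{corollary}
Minimum fill-in has an $O(\sqrt{\log n})$-approximation on AT-free graphs.
\end{corollary}

\begin{proof}
Interval graphs are chordal, and M\"ohring~\cite{Moh96} proved that every inclusion-minimal chordal supergraph of an AT-free graph is an interval graph. So the minimum fill-in of such a graph $G$ equals $\OPT_G$, and Theorem~\ref{thm:main} applies.
\end{proof}

A bipartite graph with sides $A$ and $B$ is a \emph{chain graph} if it has no induced matching of two edges. Chain completion asks for the fewest edges between $A$ and $B$ whose addition gives a chain graph. Here the direction of every non-edge is known in advance, and Lemma~\ref{lem:acmm} is not needed.

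\begin{corollary}
Chain completion has an approximation algorithm of expected ratio at most $50$.
\end{corollary}

\begin{proof}
Obtain $G$ from the input by making $A$ and $B$ cliques, and write each non-edge of $G$ as a pair in $A\times B$. Two such pairs conflict exactly when their four vertices induce a matching of two edges in the input. So every chain completion is a vertex cover of the graph of conflicts. Let $Y$ be a $2$-approximate vertex cover of that graph. The remaining pairs form a local orientation with defect set $Y$, and Theorem~\ref{thm:main} gives an interval supergraph of $G$ with at most $25|Y|$ added edges in expectation. It has no induced $4$-cycle, so its edges between $A$ and $B$ form a chain graph.
\end{proof}

\section{Conclusion}\label{sec:con}

We have shown that the number of edges needed to make a graph an interval graph is within a factor of $25$ of the optimum of a 2CNF deletion problem on its non-edges. This gives an $O(\sqrt{\log n})$-approximation, and any better algorithm for Min 2CNF Deletion would improve it directly.

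Our method does not extend to minimum fill-in on general graphs. It uses that two disjoint intervals have only two relative positions, which has no evident analogue for subtrees of a tree. It also does not give a polynomial kernel for interval completion, a question raised in~\cite{BFPP18}. It would be interesting to know whether an approximate solution can serve as the first step towards such a kernel.

\end{document}
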